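\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\eps{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Growth of the Lyapunov exponent]{Growth of the Lyapunov exponent and multiplier rigidity for polynomial automorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the upper Lyapunov exponent of a composition of complex H\'enon maps is comparable to the logarithm of the largest coefficient of its normal form, with no restriction on the Jacobians of the factors. As a consequence, every polynomial automorphism of $\C^2$ of positive entropy is determined by its multipliers up to finitely many conjugacy classes.
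\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper estimates the Lyapunov exponent of a polynomial automorphism of the plane whose coefficients become large. The motivation is McMullen's theorem \cite{M} that a rational map, unless it is a flexible Latt\`es map, is determined by its multipliers up to finitely many conjugacy classes. Our estimate gives the same rigidity for all polynomial automorphisms of $\C^2$ of positive entropy.

\medskip

We first fix notation. By Friedland and Milnor \cite{FM}, such an automorphism is conjugate to a composition
\[
f=h_k\circ\cdots\circ h_1,\qquad h_n(x,y)=(y,\;p_n(y)-\delta_nx),\qquad p_n(y)=y^{d_n}+\sum_{l=0}^{d_n-2}a_{n,l}\,y^l,
\]
with $d_n\ge2$ and $\delta_n\neq0$. The \emph{degree} of $f$ is $d=d_1\cdots d_k$, its Jacobian is $\Jac f=\delta_1\cdots\delta_k$, and $(\delta_1,\dots,\delta_k)$ is called its \emph{multi-Jacobian}. For a given multidegree $(d_1,\dots,d_k)$, the coefficients identify these maps with a Zariski open subset $\cH$ of $\C^D$, where $D=d_1+\cdots+d_k$. Only finitely many multidegrees have a given product $d$. We set
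\[
\|f\|=\max_{n,l}\{1,\,|a_{n,l}|,\,|\delta_n|\}.
\]
The map $f$ has an equilibrium measure $\mu$, whose upper Lyapunov exponent is
\[
\chi^+(f)=\lim_{n\to\infty}\frac1n\int\log\|Df^n\|\,d\mu .
\]

\begin{MainTheorem}
For every $d\ge2$ there is a constant $C$ such that every composition $f$ of degree $d$ as above satisfies
\[
\frac1{2d}\log\|f\|-C\;\le\;\chi^+(f)\;\le\;(d-1)\log\|f\|+C .
\]
\end{MainTheorem}

The content of the theorem is the lower bound. The closest earlier result is due to Cantat and Dujardin \cite{CD}. Their estimate of $\chi^+$ allows the multi-Jacobian to diverge only at a controlled rate relative to the size of the polynomials $p_n$. From it they obtain multiplier rigidity for a single H\'enon map, and for compositions whose multi-Jacobian is fixed. Removing this restriction requires handling degenerations such as $p_1=p_2=y^2$, $\delta_1=t$, $\delta_2=t^{-1}$, in which neither the polynomials nor the Jacobian move. For meromorphic families of H\'enon maps, Irokawa \cite{I} expressed the growth rate of the Lyapunov exponent in non-Archimedean terms.

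\medskip

The \emph{multipliers} of $f^n$ are the eigenvalues of $Df^n$ at the fixed points of $f^n$, which are counted with multiplicity. The \emph{unstable spectrum} of $f$ consists, for each $n$, of the list with repetitions of the eigenvalues of modulus $>1$ at the saddle fixed points of $f^n$.

\begin{corollary}\label{cor:rigid}
Only finitely many conjugacy classes of polynomial automorphisms of $\C^2$ of positive entropy share a given unstable spectrum.

Moreover, for each $d$ there are integers $N$ and $M$ such that the multipliers of $f,f^2,\dots,f^N$ determine a composition $f$ of degree $d$ up to at most $M$ choices.
\end{corollary}

Say that an algebraic subvariety $Z\subset\cH$ is \emph{stable} if, for each $n$, the number of multipliers of $f^n$ of modulus $>1$ is constant on $Z$. This holds when no periodic point changes type; compare \cite{DL}. We normalize $dd^c$ by $dd^c\log|z|=\delta_0$, and we write $\deg Z$ for the degree of the closure of $Z$ in $\mathbb P^D$.

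\begin{corollary}\label{cor:stable}
Let $Z\subset\cH$ be an irreducible algebraic subvariety of dimension $q\ge1$. Then $Z$ is not stable, and
\[
(2d)^{-q}\deg Z\;\le\;\int_Z(dd^c\chi^+)^q\;\le\;(d-1)^q\deg Z .
\]
Furthermore, the set of $f\in\cH$ with $|\Jac f|\le1$ and connected Julia set is bounded in $\C^D$.
\end{corollary}

For a meromorphic family of polynomials in one variable, the Lyapunov exponent blows up unless the family extends across the puncture after a change of coordinates \cite[Corollary 1]{FG}. The Main Theorem contains the corresponding fact for automorphisms. It also shows that the degeneration is seen by a definite proportion of the periodic points. In the next statement the multipliers are Puiseux series in $t$.

\begin{corollary}\label{cor:mero}
Let $f_t\in\cH$ depend holomorphically on $t$ in the punctured unit disk. Suppose that its coefficients are meromorphic at $0$, and that the largest order of their poles is $\omega\ge1$. Then for all large $n$, at least $d^{n-2}/4$ multipliers of $f_t^n$ have a pole of order at least $n\omega/(8d)$.
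\end{corollary}

\begin{center}$\diamond$\end{center}

We borrow the non-Archimedean viewpoint of Favre and Gauthier \cite{FG}. They read a degenerating family of polynomials as one map over $\C((t))$, and show that a bounded orbit either falls into a periodic ball or has only finitely many jets of each order. We look at the reductions of bounded orbits, which have to be taken in the right model.

In \S\ref{sec:bounded} we build this model by giving each factor $h_n$ its own scale. Three things can then happen. Either the unit bidisk is invariant, or the Jacobian is large, or one coordinate of every bounded orbit reduces to a root of a fixed polynomial $R_*$. The decisive point is that $R_*$ always has \emph{at least two distinct roots}. The normalized complex models form a compact set, so the separation of these roots is uniform.

The case of a large Jacobian is immediate (\S\ref{sec:jac}). In the remaining case (\S\ref{sec:gap}) we restrict the iterates of $f$ to a line. A polynomial of degree $d^m$ pulls two disjoint disks back to more than $d^m$ components. Applied to disks around two roots of $R_*$, this produces $d^m$ critical points with escape rate at least of order $d^{-m}\log\|f\|$, for every $m$. Summing over $m$ gives the lower bound. Relating the exponent to escape rates of critical points goes back to Przytycki \cite{P} and, for automorphisms, to Bedford and Smillie \cite{BS5}.

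The corollaries are proved in \S\ref{sec:rigid} and \S\ref{sec:families}. The passage from growth of the exponent to rigidity follows the scheme of \cite{CD}. The constants $C$, $N$ and $M$ come from compactness and Noetherianity, and we do not make them explicit.

\section{Bounded orbits over a valued field}\label{sec:bounded}

In this section $(L,|\cdot|)$ is either $\C$ or an algebraically closed non-Archimedean field, such as the field of Puiseux series. The map $f$ has the form given above, with coefficients in $L$.

\subsection{A trichotomy}
Extend $d_n$, $p_n$ and $\delta_n$ to $k$-periodic sequences indexed by $\Z$. An \emph{orbit} is a sequence satisfying
\[
y_{n+1}=p_n(y_n)-\delta_ny_{n-1},
\]
so that $f^m(y_0,y_1)=(y_{mk},y_{mk+1})$. A shift of the indices permutes the factors cyclically. It replaces $f$ by a conjugate map with the same norm.

\begin{theorem}\label{thm:tri}
Suppose that $L$ is non-Archimedean, with residue characteristic zero. At least one of the following holds.
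\begin{enumerate}
\item We have $\|f\|=1$, so that $f$ maps the closed unit bidisk into itself.
\item We have $|\Jac f|>1$.
\item After a shift of the indices, there are $r\in L$ with $|r|>1$ and a monic polynomial $R_*$ of degree $d$ over the residue field, having at least two distinct roots, with the following property. For every bounded orbit $(y_n)_{n\in\Z}$ and every $m$, the element $y_{mk+1}/r$ is integral and reduces to a root of $R_*$.
\end{enumerate}
\end{theorem}

\begin{remark}
This statement plays the role of \cite[Theorem 3]{FG}. Later we use its complex version, Proposition~\ref{prop:gap}, which rests on the same two lemmas.
\end{remark}

\subsection{The normalized model}
Let $(r_n)$ be a $k$-periodic sequence in $L^*$. In the coordinates $z_n=y_n/r_n$, orbits satisfy
\begin{equation}\label{eq:model}
P_n(z_n)=\alpha_nz_{n+1}+\beta_nz_{n-1},\qquad P_n(z)=z^{d_n}+\sum_{l=0}^{d_n-2}b_{n,l}\,z^l,
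\end{equation}
where
\[
\alpha_n=\frac{r_{n+1}}{r_n^{d_n}},\qquad \beta_n=\frac{\delta_nr_{n-1}}{r_n^{d_n}},\qquad b_{n,l}=\frac{a_{n,l}}{r_n^{d_n-l}} .
\]

\begin{lemma}\label{lem:model}
One can choose the $r_n$, positive if $L=\C$, so that $|r_n|\ge1$ and
\begin{equation}\label{eq:normal}
\max_l\{|\alpha_n|,\,|\beta_n|,\,|b_{n,l}|\}=1\quad\text{for every }n.
\end{equation}
The number $\eps=|\alpha_1\cdots\alpha_k|$ then satisfies
\begin{equation}\label{eq:eps}
\|f\|^{1/2}\le\eps^{-1}\le\|f\|^{d-1},\qquad |\Jac f|=|\beta_1\cdots\beta_k|\,\eps^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $s_n=\log|r_n|$. Condition \eqref{eq:normal} reads
\[
s_n=\max_l\left\{\frac{s_{n+1}}{d_n},\ \frac{s_{n-1}+\log|\delta_n|}{d_n},\ \frac{\log|a_{n,l}|}{d_n-l}\right\}.
\]
The right-hand side defines a $\frac12$-Lipschitz self-map of $\mathbb R^k$ for the supremum norm, so there is a unique solution. Selecting for each $n$ a term that attains the maximum, we see that it solves an invertible rational linear system with constant terms in the divisible group $\log|L^*|$. Hence $s_n\in\log|L^*|$.

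At an index where $s_n$ is minimal we have $d_ns_n\ge s_n$, so all the $s_n$ are non-negative. At an index where $s_n$ is maximal, each of the three possible equalities gives $s_n\le\log\|f\|$. Now $\eps^{-1}=\prod_{n=1}^k|r_n|^{d_n-1}$ and $\sum_n(d_n-1)\le d-1$, so $\eps^{-1}\le\|f\|^{d-1}$.

Conversely, $|a_{n,l}|$ and $|\delta_n|$ are at most $|r_n|^{d_n}\le|r_n|^{2(d_n-1)}\le\eps^{-2}$. The formula for the Jacobian follows from $\beta_n/\alpha_n=\delta_nr_{n-1}/r_{n+1}$.
\end{proof}

We keep this choice from now on. Write $r=r_1$, and let $\xi$ be the tuple $(\alpha_n,\beta_n,b_{n,l})_{1\le n\le k}$.

\subsection{The reduction has two distinct roots}
We now describe one period of the dynamics by formulas that still make sense when some $\alpha_n$ vanish. Set $A_1=\gamma_1=1$ and
\[
A_{n+1}=\alpha_nA_n^{d_n},\qquad \gamma_{n+1}=\alpha_nA_n^{d_n-1}A_{n+1}^{d_{n+1}-1}.
\]
Define polynomials in $\xi,z_0,z_1$ with integer coefficients by $w_0=z_0$, $w_1=z_1$ and
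\begin{equation}\label{eq:w}
w_{n+1}=w_n^{d_n}+\sum_{l=0}^{d_n-2}b_{n,l}A_n^{d_n-l}w_n^l-\beta_n\gamma_nw_{n-1}\qquad(1\le n\le k).
\end{equation}
Put $R_\xi(z_0,z_1)=w_{k+1}$.

Since $\gamma_{n+1}A_n=A_{n+1}^{d_{n+1}}$, induction and \eqref{eq:model} show that $w_n=A_nz_n$ along any orbit, for $1\le n\le k+1$. Induction also gives $A_n=r_n/r^{d_1\cdots d_{n-1}}$, so $A_{k+1}=r^{1-d}$. Finally $A_{k+1}$ is a monomial in the $\alpha_n$ divisible by each of them, so $|A_{k+1}|\le\eps$. By periodicity we obtain, for every $m$,
\begin{equation}\label{eq:return}
y_{(m+1)k+1}=r^d\,R_\xi(z_{mk},z_{mk+1}),\qquad |r|^{d-1}\ge\eps^{-1}.
\end{equation}

\begin{lemma}\label{lem:roots}
Let $\xi$ be a tuple with entries in an algebraically closed field of characteristic zero. Suppose that $\beta_1=0$, that $\alpha_1\cdots\alpha_k=0$, and that for each $n$ the entries $\alpha_n,\beta_n,b_{n,l}$ are not all zero. Then $R_\xi$ is a monic polynomial of degree $d$ in $z_1$ alone, and it has at least two distinct roots.
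\end{lemma}

\begin{proof}
As $\beta_1=0$, each $w_n$ with $n\ge1$ is a monic polynomial in $z_1$ of degree $d_1\cdots d_{n-1}$. Let $j$ be the first index with $\alpha_j=0$. For $n>j$ we have $A_n=\gamma_n=0$, hence $w_{n+1}=w_n^{d_n}$. So $R_\xi$ is a power of $w_{j+1}$.

Put $s=d_j$, $W=w_j$ and $q=\deg W$. Then
\[
w_{j+1}=W^s+\sum_{l=0}^{s-2}b'_lW^l-S,\qquad b'_l=b_{j,l}A_j^{s-l},\qquad S=\beta_j\gamma_jw_{j-1},
\]
where $A_j$ and $\gamma_j$ are non-zero. If $\beta_j=0$, then $S=0$. Otherwise $j\ge2$, and $S$ is a non-constant polynomial of degree less than $q$.

Suppose that $w_{j+1}$ has a single root $c$. Then $w_{j+1}=V^s$ with $V=(z_1-c)^q$, and we argue as for the uniqueness of approximate roots. We have
\[
(W-V)(W^{s-1}+W^{s-2}V+\cdots+V^{s-1})=S-\sum_{l=0}^{s-2}b'_lW^l .
\]
The second factor on the left has degree $(s-1)q$, with leading coefficient $s\neq0$. The right-hand side has smaller degree. Hence $W=V$ and $S=\sum_lb'_lW^l$.

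Since $\deg S<q$, this forces $b'_l=0$ for $l\ge1$, and $S$ is constant. Therefore $\beta_j=0$ and $b'_0=S=0$. Thus $\alpha_j$, $\beta_j$ and all the $b_{j,l}$ vanish, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tri}}
If $\eps=1$, then \eqref{eq:eps} gives Case (1). If $\eps<1$ and $|\beta_n|=1$ for all $n$, it gives Case (2). Otherwise we shift the indices so that $|\beta_1|<1$. By \eqref{eq:normal}, Lemma~\ref{lem:roots} applies to the reduction of $\xi$. Let $R_*$ be the polynomial it provides.

Take a bounded orbit, and set $\sigma=\sup_n|z_n|$. If $|z_n|>1$, then \eqref{eq:model} gives $|z_n|^2\le\sigma$. This forces $\sigma\le1$. By \eqref{eq:return} we have $|r|>1$ and $|R_\xi(z_{mk},z_{mk+1})|\le|r|^{1-d}<1$. Reducing this inequality gives Case (3). \qed

\subsection{The complex version}

\begin{proposition}\label{prop:gap}
There are constants $0<\kappa<1$ and $0<\eta\le\kappa/15$, depending only on $d$, with the following property. Suppose that $L=\C$, $|\beta_1|\le\eta$ and $\eps\le\eta$. Then there are $\rho\ge5$, two open disks $\Delta_1,\Delta_2\subset\{|z|<\rho\}$ with disjoint closures, and a polynomial $R_*$ vanishing at their centers, such that
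\[
|R_\xi(z_0,z_1)-R_*(z_1)|<|R_*(z_1)|\quad\text{and}\quad|R_\xi(z_0,z_1)|\ge\kappa
\]
whenever $|z_0|\le\rho$ and $z_1\in\partial\Delta_1\cup\partial\Delta_2$.
\end{proposition}

\begin{proof}
We may fix the multidegree. The complex tuples satisfying \eqref{eq:normal} form a compact set $\mathcal C$. Let $\mathcal C_0$ be the closed subset where $\beta_1=\alpha_1\cdots\alpha_k=0$.

Take $\xi_*\in\mathcal C_0$ and set $R_*=R_{\xi_*}$. By Lemma~\ref{lem:roots}, we can choose two disks with disjoint closures, centered at roots of $R_*$, with no root on their boundaries. Choose $\rho\ge5$ so that they lie in $\{|z|<\rho\}$. Let $2\kappa_*$ be the minimum of $|R_*|$ on the two circles. For $\xi$ in an open neighborhood of $\xi_*$, continuity gives $|R_\xi(z_0,z_1)-R_*(z_1)|<\kappa_*$ for all the $(z_0,z_1)$ in the statement.

Finitely many of these neighborhoods cover $\mathcal C_0$. Take $\kappa<1$ smaller than the corresponding numbers $\kappa_*$. By compactness, their union contains the set $\{|\beta_1|\le\eta,\ |\alpha_1\cdots\alpha_k|\le\eta\}\cap\mathcal C$ once $\eta$ is small enough.
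\end{proof}

\section{The Jacobian is large}\label{sec:jac}

From now on $L=\C$, and $C$ denotes constants that depend only on $d$. In view of \eqref{eq:eps}, the Main Theorem follows from
\begin{equation}\label{eq:goal}
\frac1d\log\eps^{-1}-C\;\le\;\chi^+(f)\;\le\;\log\eps^{-1}+C .
\end{equation}
We use the following results of Bedford and Smillie.
\begin{itemize}
\item[(A)] The functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}(\cdot)\|$ are continuous and plurisubharmonic on $\C^2$. The measure $\mu=dd^cG^+\wedge dd^cG^-$ is an invariant probability measure with compact support. For any line $\ell$, the currents $d^{-n}[f^n(\ell)]$ converge to a positive multiple of $dd^cG^-$. See \cite{BS1}.
\item[(B)] The measure $\mu$ is ergodic. Its exponents satisfy $\chi^+\ge\log d$, $\chi^-\le-\log d$ and $\chi^++\chi^-=\log|\Jac f|$. The function $\chi^+$ is plurisubharmonic on $\cH$. See \cite{BS3}.
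\end{itemize}

By \eqref{eq:normal}, for $|z|\ge5$ we have
\begin{equation}\label{eq:P}
|P_n(z)-z^{d_n}|\le\tfrac54|z|^{d_n-2}\le\tfrac1{20}|z|^{d_n}.
\end{equation}
Consider a bounded orbit $(z_n)_{n\in\Z}$ with $\sigma=\sup_n|z_n|$. If $\sigma>5$, then \eqref{eq:model} and \eqref{eq:P} give $\frac{19}{20}\sigma^2\le2\sigma$, which is absurd. So $\sigma\le5$.

In the coordinates $z_n$, the differential of $h_n$ therefore has norm at most $C/\alpha_n$ along bounded orbits. This proves the upper bound in \eqref{eq:goal}. It also shows that every multiplier $\lambda$ of $f^n$ satisfies
\begin{equation}\label{eq:mult}
\log^+|\lambda|\le n\big((d-1)\log\|f\|+C\big).
\end{equation}

\begin{proof}[Proof of the lower bound when $\eps>\eta$ or $\min_n|\beta_n|>\eta$]
In the first case it is enough to note that $\chi^+>0$. In the second case, (B) and \eqref{eq:eps} give
\[
\chi^+(f)\ge\log|\Jac f|\ge\log\eps^{-1}+k\log\eta .\qedhere
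\]
\end{proof}

\section{One of the coefficients $\beta_n$ is small}\label{sec:gap}

This section finishes the proof of \eqref{eq:goal}. A shift of the indices changes neither $\chi^+$ nor $\eps$, so we may assume that $|\beta_1|\le\eta$ and $\eps\le\eta$. Then Proposition~\ref{prop:gap} applies, and \eqref{eq:return} gives $\kappa r^{d-1}\ge15$. In particular the number
\[
B=\frac1d\big(\log(\kappa r^d)-2\big)
\]
is positive.

Consider the orbits starting on the line $\ell=\{y_0=0\}$, parametrized by $x=y_1$. For $n\ge1$, $y_n$ is a monic polynomial in $x$ of degree $D_n=d_1\cdots d_{n-1}$. Set
\[
Y_m=y_{mk+1},\qquad g(x)=G^+(0,x),
\]
so that $Y_m$ has degree $d^m$. We state two lemmas, whose proofs are given at the end of the section. Critical points are always counted with multiplicity.

\begin{lemma}\label{lem:escape}
The following hold at every $x\in\C$.
\begin{enumerate}
\item For all $n\ge1$ we have $|z_{n-1}|\le\max\{5,|z_n|\}$.
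\item If $|z_n|\ge5$, then $|z_{n+1}|>|z_n|$ and $|y_{n+1}-y_n^{d_n}|\le\frac14|y_n|^{d_n}$.
\item If $|Y_m|\ge5r$, then $g$ and the numbers $d^{-N}\log|Y_N|$ for $N\ge m$ all lie within $d^{-m}$ of $d^{-m}\log|Y_m|$.
\end{enumerate}
Moreover $g(x)=\log|x|+o(1)$ at infinity, and $g$ is harmonic outside the set $\{x:\ |z_n|\le5\text{ for all }n\ge0\}$.
\end{lemma}

\begin{lemma}\label{lem:count}
For $0\le m<N$, the polynomial $Y_N$ has at least $d^m$ critical points $c$ with $g(c)\ge d^{-m}B$.
\end{lemma}

By Lemma~\ref{lem:escape}, $\nu=dd^cg$ is a compactly supported probability measure, and $g(c)=\int\log|x-c|\,d\nu(x)$ for every $c$. We have $Y_N'=d^N\prod_c(x-c)$, where the product runs over the critical points of $Y_N$. Hence
\[
\int\log|Y_N'|\,d\nu=N\log d+\sum_cg(c).
\]
Lemma~\ref{lem:count} bounds the last sum from below:
\[
\sum_cg(c)=\int_0^\infty\#\{c:\ g(c)\ge s\}\,ds\ge\sum_{m=0}^{N-1}d^m\big(d^{-m}-d^{-m-1}\big)B=N\Big(1-\frac1d\Big)B .
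\]
View $\nu$ as the measure $dd^cG^+\wedge[\ell]$ on $\C^2$. Since $Y_N'$ is an entry of the matrix $Df^N$, we get for every $N\ge1$
\begin{equation}\label{eq:line}
\frac1N\int\log\|Df^N\|\,d\nu\ge\log d+\Big(1-\frac1d\Big)B .
\end{equation}

By Lemma~\ref{lem:escape}, the probability measures $f^n_*\nu=dd^cG^+\wedge d^{-n}[f^n(\ell)]$ are supported in a fixed bidisk. By (A) and the continuity of $G^+$, they converge to a multiple of $\mu$, and hence to $\mu$.

Fix $M\ge1$ and take $N=qM$ in \eqref{eq:line}. By the chain rule, the left-hand side is at most
\[
\frac1q\sum_{i=0}^{q-1}\frac1M\int\log\|Df^M\|\,d(f^{iM}_*\nu),
\]
which tends to $\frac1M\int\log\|Df^M\|\,d\mu$ as $q\to\infty$. Letting $M\to\infty$ and using \eqref{eq:return}, we conclude that
\[
\chi^+(f)\ge\log d+\Big(1-\frac1d\Big)B\ge\frac{d-1}d\log r-C\ge\frac1d\log\eps^{-1}-C .
\]
This proves \eqref{eq:goal} and the Main Theorem.

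\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Assertion (1) holds for $n=1$ because $z_0=0$. Assume it for some $n$. If $|z_n|<5$, it holds trivially for $n+1$. If $|z_n|\ge5$, then $|\beta_nz_{n-1}|\le|z_n|\le\frac15|z_n|^{d_n}$, so \eqref{eq:model} and \eqref{eq:P} give
\[
|\alpha_nz_{n+1}-z_n^{d_n}|\le\tfrac14|z_n|^{d_n}.
\]
As $\alpha_n\le1$, this implies $|z_{n+1}|>|z_n|$, and hence (1) for $n+1$. Multiplying the inequality by $r_n^{d_n}$ completes the proof of (2).

Suppose that $|z_n|\ge5$. By (2), for every $i\ge n$ we have
\[
\big|D_{i+1}^{-1}\log|y_{i+1}|-D_i^{-1}\log|y_i|\big|\le D_{i+1}^{-1}\log\tfrac43 .
\]
The sum of these errors over $i\ge n$ is less than $D_n^{-1}$. By (1) we have $g=\lim d^{-N}\log^+|Y_N|$, so (3) follows. The same estimate shows that on $\{|z_n|>5\}$ the function $g$ is a uniform limit of harmonic functions.

Finally $Y_m$ is monic, so (3) gives $\limsup_{x\to\infty}\big|g(x)-\log|x|\big|\le d^{-m}$ for every $m$.
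\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $Q$ be a non-constant polynomial and $\Delta$ an open disk. The components of $Q^{-1}(\Delta)$ are simply connected by the maximum principle. The Riemann--Hurwitz formula therefore gives
\begin{equation}\label{eq:RH}
\#\{\text{components of }Q^{-1}(\Delta)\}=\deg Q-\#\{\text{critical points of }Q\text{ in }Q^{-1}(\Delta)\}.
\end{equation}
Apply this to $Q=Y_m/r=z_{mk+1}$ and to the two disks of Proposition~\ref{prop:gap}. Since $Q$ has $d^m-1$ critical points, the set $Q^{-1}(\Delta_1\cup\Delta_2)$ has at least $d^m+1$ components. Let $U$ be one of them.

On $\partial U$ we have $z_{mk+1}\in\partial\Delta_1\cup\partial\Delta_2$, and $|z_{mk}|\le\rho$ by Lemma~\ref{lem:escape}(1). So \eqref{eq:return} and Proposition~\ref{prop:gap} give
\[
|r^{-d}Y_{m+1}-R_*\circ Q|<|R_*\circ Q|\quad\text{and}\quad|Y_{m+1}|\ge\kappa r^d\ge15r\qquad\text{on }\partial U .
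\]
The polynomial $R_*\circ Q$ vanishes somewhere in $U$, because $Q$ maps $U$ onto one of the two disks. By Rouch\'e's theorem, so does $Y_{m+1}$.

Lemma~\ref{lem:escape}(2) applies on $\partial U$ for all $n\ge(m+1)k+1$. For these $n$, Rouch\'e's theorem shows that $y_{n+1}$ has $d_n$ times as many zeros in $U$ as $y_n$. Hence $Y_N$ has a zero in $U$. On the other hand, Lemma~\ref{lem:escape}(3) gives
\[
|Y_N|\ge T\ \text{ on }\partial U,\qquad\text{where}\quad\log T=d^{N-m-1}\big(\log(\kappa r^d)-1\big).
\]

The set $\{|Y_N|<T\}$ thus meets every $U$ and avoids every $\partial U$. It has at least $d^m+1$ components. By \eqref{eq:RH}, at least $d^m$ of the $d^N-1$ critical points of $Y_N$ satisfy $|Y_N(c)|\ge T$. Since $T\ge\kappa r^d/e>5r$, Lemma~\ref{lem:escape}(3) applies at these points and yields
\[
g(c)\ge d^{-N}(\log T-1)\ge d^{-m-1}\big(\log(\kappa r^d)-2\big)=d^{-m}B .\qedhere
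\]
\end{proof}

\section{Rigidity of the multiplier spectrum}\label{sec:rigid}

We now prove Corollary~\ref{cor:rigid}. A bounded constructible subset of $\C^D$ is finite, so the Main Theorem has the following consequence:
\begin{equation}\label{eq:finite}
\text{a constructible subset of $\cH$ on which $\chi^+$ is constant is finite.}
\end{equation}

\medskip
\noindent\textbf{Step 1}: the multipliers depend algebraically on $f$.

\smallskip
The fixed points of $f^n$ are the solutions of the system
\[
p_i(y_i)-y_{i+1}-\delta_iy_{i-1}=0,\qquad i\in\Z/nk\Z .
\]
The leading terms $y_i^{d_i}$ are monic and pairwise coprime. The quotient algebra is therefore free of rank $d^n$ over the ring of polynomials on $\C^D$. Let $\Pi_n(f;X)$ be the norm of the element $\det(X-Df^n)$ of this algebra. It is monic of degree $2d^n$ in $X$, its coefficients are polynomials in $f$, and its roots are the multipliers of $f^n$. Set
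\[
L_n(f)=\frac1{nd^n}\sum_{\Pi_n(f;\lambda)=0}\log^+|\lambda| .
\]
By Jensen's formula, $L_n$ is plurisubharmonic.

\medskip
\noindent\textbf{Step 2}: the multipliers determine $\chi^+$.

\smallskip
Bedford, Lyubich and Smillie \cite{BLS} proved that $f^n$ has $d^n-o(d^n)$ saddle fixed points, and that the average of $\frac1n\log|\lambda^u|$ over their unstable multipliers $\lambda^u$ tends to $\chi^+(f)$. The other fixed points have total multiplicity $o(d^n)$. By \eqref{eq:mult}, it follows that
\begin{equation}\label{eq:BLS}
\lim_{n\to\infty}L_n(f)=\chi^+(f)\qquad\text{for every }f\in\cH .
\end{equation}

\medskip
\noindent\textbf{Step 3}: the unstable spectrum determines finitely many maps.

\smallskip
Fix $f_0$. Its unstable spectrum determines the number of saddles, and hence the degree $d$. It thus suffices to work in one space $\cH$ of degree $d$.

Let $U_n(X)=\prod(X-\lambda^u)$, where the product runs over the saddle fixed points of $f_0^n$. The set
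\[
Z=\{f\in\cH:\ U_n\text{ divides }\Pi_n(f;\cdot)\text{ for all }n\}
\]
is Zariski closed in $\cH$. It contains every map of $\cH$ with the same unstable spectrum as $f_0$.

Take $f\in Z$. By Step 2, $\Pi_n(f;\cdot)$ has at most $d^n+o(d^n)$ roots of modulus $>1$, and the roots of $U_n$ account for $d^n-o(d^n)$ of them. By \eqref{eq:mult}, the remaining ones contribute $o(1)$ to $L_n(f)$. The same is true for $f_0$. So \eqref{eq:BLS} gives $\chi^+(f)=\chi^+(f_0)$, and $Z$ is finite by \eqref{eq:finite}.

\medskip
\noindent\textbf{Step 4}: finitely many periods suffice.

\smallskip
The sets
\[
\{(f,f')\in\cH\times\cH:\ \Pi_n(f;\cdot)=\Pi_n(f';\cdot)\text{ for all }n\le N\}
\]
are Zariski closed and decrease with $N$, so they stabilize. For $N$ large, all the $L_n$ are therefore constant on each fiber of the morphism $(\Pi_1,\dots,\Pi_N)$. These fibers are finite by \eqref{eq:BLS} and \eqref{eq:finite}. A morphism of varieties with finite fibers has fibers of bounded cardinality. Taking the largest $N$, and adding these bounds over the multidegrees of product $d$, completes the proof. \qed

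\section{Algebraic and meromorphic families}\label{sec:families}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Suppose that $Z$ is stable. The roots of $\Pi_n$ of modulus $>1$ keep this property under a small perturbation, and their number is constant on $Z$. Their product is therefore holomorphic on the smooth locus of $Z$. Its inverse is a bounded holomorphic function on a connected quasi-projective manifold, so it is constant. Hence every $L_n$ is constant on the smooth locus. This contradicts \eqref{eq:BLS} and \eqref{eq:finite}.

\smallskip
Next, by (B) and the Main Theorem, $\chi^+$ extends to a locally bounded plurisubharmonic function on $\C^D$ satisfying the same inequalities. Let $\bar Z$ be the closure of $Z$ in $\C^D$. For a locally bounded plurisubharmonic function $u$ on $\C^D$, put $m(u)=\int(dd^cu)^q\wedge[\bar Z]$. The measure in this integral does not charge $\bar Z\setminus Z$, and $m(\log\|\cdot\|)=\deg Z$.

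We use the classical comparison principle: if $v$ tends to infinity and $u\ge v-O(1)$, then $m(u)\ge m(v)$. Indeed, take $0<\theta<1$. The function $\max\{u,\theta v+A\}$ equals $u$ near infinity, so it has the same mass as $u$ by Stokes' theorem. It equals $\theta v+A$ on any given ball once $A$ is large, so $m(u)\ge\theta^qm(v)$. Applying this principle to the two inequalities of the Main Theorem gives the bounds on $m(\chi^+)$.

\smallskip
Finally, if $|\Jac f|\le1$ and the Julia set of $f$ is connected, then $\chi^+(f)=\log d$ by \cite{BS6}. The Main Theorem then bounds $\|f\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mero}]
Write the sum of the orders of the poles of the $2d^n$ multipliers of $f_t^n$ as $nd^n\ell_n$. The function $L_n(f_t)-\ell_n\log|t|^{-1}$ is subharmonic on the punctured disk and bounded near $0$. By \eqref{eq:mult}, it is at most some constant $C'$ on the circle $|t|=\frac12$, independently of $n$. The maximum principle gives
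\[
L_n(f_t)\le\ell_n\log|t|^{-1}+C'\qquad\text{for }0<|t|\le\tfrac12 .
\]
Let $n\to\infty$, and use \eqref{eq:BLS} and the Main Theorem. Since $\log\|f_t\|=\omega\log|t|^{-1}+O(1)$, letting $t\to0$ afterwards yields
\[
\liminf_{n\to\infty}\ell_n\ge\frac{\omega}{2d}.
\]

Suppose that exactly $\theta_nd^n$ multipliers have a pole of order at least $n\omega/(8d)$. By \eqref{eq:mult}, no pole has order greater than $n(d-1)\omega$. Hence
\[
\ell_n\le\theta_n(d-1)\omega+\frac{\omega}{4d}.
\]
It follows that $\liminf\theta_n\ge\frac1{4d(d-1)}>\frac1{4d^2}$, which proves the corollary.
\end{proof}

\begin{thebibliography}{BLS}

\bibitem[BLS]{BLS}
E.~Bedford, M.~Lyubich and J.~Smillie.
\newblock Distribution of periodic points of polynomial diffeomorphisms of $\C^2$.
\newblock {\em Invent. Math.}, 114:277--288, 1993.

\bibitem[BS1]{BS1}
E.~Bedford and J.~Smillie.
\newblock Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity.
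\newblock {\em Invent. Math.}, 103:69--99, 1991.

\bibitem[BS3]{BS3}
E.~Bedford and J.~Smillie.
\newblock Polynomial diffeomorphisms of $\C^2$. III. Ergodicity, exponents and entropy of the equilibrium measure.
\newblock {\em Math. Ann.}, 294:395--420, 1992.

\bibitem[BS5]{BS5}
E.~Bedford and J.~Smillie.
\newblock Polynomial diffeomorphisms of $\C^2$. V. Critical points and Lyapunov exponents.
\newblock {\em J. Geom. Anal.}, 8:349--383, 1998.

\bibitem[BS6]{BS6}
E.~Bedford and J.~Smillie.
\newblock Polynomial diffeomorphisms of $\C^2$. VI. Connectivity of $J$.
\newblock {\em Ann. of Math.}, 148:695--735, 1998.

\bibitem[CD]{CD}
S.~Cantat and R.~Dujardin.
\newblock Multiplier rigidity for complex H\'enon maps.
\newblock arXiv:2603.09445, 2026.

\bibitem[DL]{DL}
R.~Dujardin and M.~Lyubich.
\newblock Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$.
\newblock {\em Invent. Math.}, 200:439--511, 2015.

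\bibitem[FG]{FG}
C.~Favre and T.~Gauthier.
\newblock Continuity of the Green function in meromorphic families of polynomials.
\newblock {\em Algebra Number Theory}, 12:1471--1487, 2018.

\bibitem[FM]{FM}
S.~Friedland and J.~Milnor.
\newblock Dynamical properties of plane polynomial automorphisms.
\newblock {\em Ergodic Theory Dynam. Systems}, 9:67--99, 1989.

\bibitem[I]{I}
R.~Irokawa.
\newblock Hybrid dynamics of H\'enon mappings.
\newblock arXiv preprint, 2022.

\bibitem[M]{M}
C.~McMullen.
\newblock Families of rational maps and iterative root-finding algorithms.
\newblock {\em Ann. of Math.}, 125:467--493, 1987.

\bibitem[P]{P}
F.~Przytycki.
\newblock Hausdorff dimension of harmonic measure on the boundary of an attractive basin for a holomorphic map.
\newblock {\em Invent. Math.}, 80:161--179, 1985.

\end{thebibliography}

\end{document}
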